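\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}

\title{Special Lagrangian tori in complements of\\ anticanonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove existence results for special Lagrangian submanifolds in the complement of an anticanonical divisor of a compact K\"ahler manifold, without any symmetry or curvature assumption on the K\"ahler form. Special Lagrangian submanifolds of the strata of the divisor lift to thin torus bundles in the complement, as predicted by Auroux, provided certain Chern classes vanish on them. If the divisor has a zero-dimensional stratum then, in every dimension and for every K\"ahler form, special Lagrangian tori fibre a subset of density one for the Calabi--Yau measure. A similar result holds for all simple normal crossing anticanonical divisors in Fano threefolds, for every K\"ahler form in the anticanonical class.
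\end{abstract}

\section{Introduction}

Since the work of Strominger, Yau and Zaslow \cite{SYZ}, mirror symmetry has been understood as a duality between fibrations by special Lagrangian tori. Auroux \cite{Au1,Au2} extended this picture to a compact K\"ahler manifold $(X,\omega)$ with an anticanonical divisor $D$. The complement of $D$ carries a holomorphic volume form $\Omega$ with poles along $D$, and a submanifold $L\subset X\setminus D$ of middle dimension is special Lagrangian if
\[
\omega|_L=0,\qquad \im (e^{-i\vartheta}\Omega)|_L=0
\]
for a constant $\vartheta$. The mirror of $X$ should be built from a moduli space of special Lagrangian tori in $X\setminus D$. Auroux also conjectured that close to $D$ these tori are circle bundles over special Lagrangian tori of $D$, see \cite[Section 7]{Au1}. Everything in this programme rests on the existence of the tori, and for a general K\"ahler form in dimension three or more we know of no earlier construction of even one of them.

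In this paper we construct such tori for arbitrary K\"ahler forms. Section \ref{sec:main} contains the precise statements and their proofs. We show that a closed special Lagrangian submanifold of a stratum of $D$ of codimension $k$ lifts to a family of special Lagrangian $T^k$-bundles in $X\setminus D$, provided the Chern classes of the normal directions vanish on it. For $k=1$ this is the existence part of Auroux's conjecture, and the condition is necessary. The radii of the $k$ circles may be of completely different sizes, and the estimates are uniform in all of them. It follows that if $D$ has a zero-dimensional stratum, then special Lagrangian tori fibre an open set of density one for the measure $|\Omega\wedge\overline\Omega|$. When $D$ is a smooth surface in a Fano threefold we must first find tori in $D$ itself, where the induced metric need not be Ricci-flat. We do this by a compactness argument for pseudo-holomorphic curves. For instance, the complement of every smooth quartic in $\C P^3$ with the Fubini--Study metric contains open sets fibred by special Lagrangian tori.

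The earlier constructions known to us use either symmetry or a special metric. Fibrations invariant under a torus action were found by Goldstein \cite{Go}, Gross \cite{Gs} and Auroux \cite{Au1,Au2}. The closest result is due to Collins, Jacob and Lin \cite{CJL}. For the complete Ricci-flat metric of Tian and Yau they lift special Lagrangian submanifolds from a smooth divisor to its complement, and in dimension two they obtain a global fibration. That metric has infinite volume, and its K\"ahler form does not extend to $X$. Our way of sweeping out a surface by tori in Section \ref{sec:K3} follows theirs, with an almost complex structure in place of hyperk\"ahler rotation. That special Lagrangian surfaces are pseudo-holomorphic is a known observation, compare \cite{Do,Jo}. The idea of asking for a fibration on most of the Calabi--Yau measure comes from Li's work \cite{Li} on degenerating compact Ricci-flat manifolds, where the tori are obtained from Zhang's perturbation theorem \cite{Zh}.

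We do not construct a fibration of all of $X\setminus D$. Our tori lie near $D$, where the Calabi--Yau measure concentrates, and they may occupy little of the symplectic volume. Nor do we show that every special Lagrangian torus near $D$ is one of ours. For K\"ahler forms given only on the open manifold, a global fibration can fail to exist already on $(\C^*)^2$, as Yuan \cite{Yu} has shown.

\paragraph{Outline of the paper}
Section \ref{sec:basics} recalls the deformation theory of special Lagrangian submanifolds and describes where the Calabi--Yau measure is concentrated. In Section \ref{sec:model} we introduce coordinates near a stratum and reduce the problem to one scalar equation. Section \ref{sec:K3} deals with holomorphic curves in K3 surfaces. The main theorems are in Section \ref{sec:main}, and Section \ref{sec:other} gives some complements. Appendix \ref{app} proves the uniform elliptic estimate.

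\section{Almost Calabi--Yau manifolds}\label{sec:basics}

\subsection{Special Lagrangian submanifolds}

An \emph{almost Calabi--Yau manifold} is a K\"ahler manifold $(Y,\omega)$ with a nowhere vanishing holomorphic volume form $\eta$. No relation between $\omega$ and $\eta$ is required. All our Lagrangian submanifolds are closed, connected and embedded.

Let $\Lambda\subset Y$ be special Lagrangian. After multiplying $\eta$ by a constant we may assume that $\im\eta|_\Lambda=0$. Then $\eta|_\Lambda$ is a real volume form. It orients $\Lambda$, and it equals $m\,\vol_\Lambda$ for a positive function $m$. Set
\[
A\varphi=-m^{-1}\operatorname{div}(m\nabla\varphi),\qquad
\cH(\Lambda)=\{a\in\Omega^1(\Lambda) : da=0,\ d(m*a)=0\}\cong H^1(\Lambda;\R).
\]
We identify a neighbourhood of $\Lambda$ with a neighbourhood of the zero section of $T^*\Lambda$ so that $\omega=d(p\,dq)$. McLean's first variation formula then reads
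\begin{equation}\label{eq:firstvar}
\frac{d}{dr}\Big|_{r=0}\im\eta\,|_{\operatorname{graph}(r\,d\varphi)}=(A\varphi)\,\eta|_\Lambda .
\end{equation}

\begin{theorem}[McLean \cite{Mc}, Joyce {\cite[Chapter 8]{Jo}}]\label{thm:McLean}
{\rm(a)} There are a ball $B\subset H^1(\Lambda;\R)$ about $0$ and a smooth family of closed $1$-forms $a_b$, $b\in B$, with $a_0=0$ and $[a_b]=b$, whose graphs $\Lambda_b$ are special Lagrangian. Every special Lagrangian submanifold smoothly close to $\Lambda$ is one of the $\Lambda_b$. The derivative of $b\mapsto a_b$ at $0$ is the isomorphism $H^1(\Lambda;\R)\to\cH(\Lambda)$.

{\rm(b)} If $\omega_\tau$ is a smooth family of cohomologous K\"ahler forms with $\omega_0=\omega$, then for small $\tau$ there is a special Lagrangian submanifold of $(Y,\omega_\tau,\eta)$ close to $\Lambda$.
\end{theorem}

We call $\Lambda$ \emph{regular} if the evaluation $\cH(\Lambda)\to T_q^*\Lambda$ is an isomorphism for every $q\in\Lambda$. In that case the $\Lambda_b$ with $b$ small foliate a neighbourhood of $\Lambda$. An open set is called \emph{fibred} if it admits a proper submersion, onto a possibly disconnected base, whose fibres are special Lagrangian tori.

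\begin{examples}\label{ex:regular}
(1) A point is regular when $\dim Y=0$, and a special Lagrangian circle is regular when $\dim_\C Y=1$.

(2) A special Lagrangian torus in a complex surface is regular. Indeed, a non-zero element of $\cH(\Lambda)$ is locally $d\varphi$ with $A\varphi=0$, so its zeros are isolated and have negative index. On a torus there can be none, and $\dim\cH(\Lambda)=2$.
\end{examples}

\subsection{Logarithmic volume forms}

From now on $(X,\omega)$ is a compact K\"ahler manifold of complex dimension $n$, and $D=\sum D_j\neq\emptyset$ is a divisor with simple normal crossings. The meromorphic $n$-form $\Omega$ has simple poles along $D$ and no other zeros or poles. We write $s_j$ for a local equation of $D_j$. By $|s_j|$ we mean the norm of the defining section in a fixed Hermitian metric on $\cO(D_j)$.

A \emph{stratum} is a connected component $S$ of an intersection of $k\geq1$ of the $D_j$. An \emph{ordering} of $S$ is a choice of labels $D_1,\dots,D_k$ for these components. Let $S^\circ$ be the part of $S$ which lies on no other component. Near a point of $S^\circ$,
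\[
\Omega=\frac{ds_1}{s_1}\wedge\dots\wedge\frac{ds_k}{s_k}\wedge\eta'
\]
with $\eta'$ holomorphic. The \emph{residue} $\eta=\eta'|_{S^\circ}$ makes $(S^\circ,\omega)$ an almost Calabi--Yau manifold. A point of $X\setminus D$ near $S$ is \emph{$\delta$-separated} for the ordering if
\[
|s_j|\leq\delta\,|s_{j+1}|\qquad\text{for } 1\leq j<k .
\]
For $k=1$ this condition is empty.

The \emph{Calabi--Yau measure} $\mu=|\Omega\wedge\overline\Omega|$ has infinite mass. We exhaust $X\setminus D$ by the compact sets
\[
X_T=\Big\{\prod\nolimits_j|s_j|\geq e^{-T}\Big\},
\]
where the product is over all components of $D$.

\begin{lemma}\label{lm:measure}
Let $Z$ be the union of the strata of largest codimension $k$, with its Riemannian measure. Then $\mu(X_T)\geq cT^k$ for large $T$, with $c>0$. Let $K\subset Z$ be compact and let $\delta>0$. Suppose that an open set $W$ contains all points of some neighbourhood of $K$ which are $\delta$-separated for some ordering. Then
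\[
\mu(X_T\setminus W)\leq C\vol(Z\setminus K)\,T^k+C'\,T^{k-1}\qquad\text{for } T\geq1,
\]
where $C$ does not depend on $K$ or $W$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many closed coordinate polydiscs with coordinates $(s_1,\dots,s_l,z)$, $l\leq k$, in which $D=\{s_1\cdots s_l=0\}$. Write $s_j=e^{-x_j+i\theta_j}$. In each polydisc $\mu$ is comparable to Lebesgue measure in $(x,\theta,z)$, the $x_j$ are bounded below, and $X_T$ lies between two sets of the form $\{\sum x_j\leq T+\mathrm{const}\}$. This gives the lower bound. It also shows that polydiscs with $l<k$ contribute $O(T^{k-1})$.

Let $l=k$. If a point $(s,z)$ is not in $W$, then either $(0,z)\notin K$, or one of the $x_j$ is bounded, or two of the $x_j$ differ by a bounded amount. The first case contributes at most $C\vol(Z\setminus K)T^k$, and the other two contribute $O(T^{k-1})$.
\end{proof}

\section{A neighbourhood of a stratum}\label{sec:model}

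Fix an ordered stratum $S$ of codimension $k$ and a special Lagrangian submanifold $\Lambda\subset S^\circ$. Normalize $\Omega$ so that $\eta|_\Lambda$ is real. Throughout this section we assume that
\begin{equation}\label{eq:chern}
c_1(\cO(D_j))|_\Lambda=0\quad\text{in } H^2(\Lambda;\R),\qquad j=1,\dots,k.
\end{equation}

\subsection{The symplectic model}

Near $\Lambda$ consider the flag $S=S_k\subset\dots\subset S_0=X$, where $S_j=D_1\cap\dots\cap D_j$. Let $E_j$ be the restriction to $\Lambda$ of the Hermitian normal bundle of $S_j$ in $S_{j-1}$. It is isomorphic to $\cO(D_j)|_\Lambda$, so by \eqref{eq:chern} it has a flat unitary connection. Let $\zeta_j=R_je^{i\theta_j}$ be the fibre coordinate in a local flat unitary frame. The function $R_j$ and the closed form $d\theta_j$ are globally defined. The model is
\[
T^*\Lambda\times_\Lambda(E_1\oplus\dots\oplus E_k),\qquad
\omega=d\Big(p\,dq+\sum\nolimits_j\tfrac12R_j^2\,d\theta_j\Big).
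\]

We identify a neighbourhood of $\Lambda$ in $X$ with a neighbourhood of $\Lambda$ in the model, going up the flag. For $S_k$ we use the identification with $T^*\Lambda$ from Section \ref{sec:basics}. Suppose that $S_j$ has been identified with $\{\zeta_1=\dots=\zeta_j=0\}$. The Hermitian normal bundle of $S_j$ in $S_{j-1}$ is also its symplectic normal bundle, and near $\Lambda$ it is unitarily isomorphic to the pull-back of $E_j$. By the symplectic neighbourhood theorem \cite{MS1}, the identification extends to $S_{j-1}$ with this isomorphism as its normal derivative. In the resulting coordinates:
\begin{itemize}
\item $S_j=\{\zeta_1=\dots=\zeta_j=0\}$;
\item at points of $S_j$, the $\zeta_j$-plane is a complex line with complex linear coordinate $\zeta_j$.
\end{itemize}
For $j>1$ the divisor $D_j$ need not be the hyperplane $\{\zeta_j=0\}$, because the components of $D$ need not be orthogonal. This is why we work where the radii are well separated.

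\subsection{The volume form in polar coordinates}

Write $x=(q,p)$ for a point of $T^*\Lambda$ and introduce
\[
t_j=R_j/R_{j+1}\quad(j<k),\qquad t_k=R_k,
\]
so that $R_j=t_j\cdots t_k$.

\begin{lemma}\label{lm:polar}
There are a neighbourhood $V$ of $\Lambda$ in $T^*\Lambda$ and constants $\delta_0,C>0$ such that the region $\cN=\{x\in V,\ 0<t_j<\delta_0\}$ has the following properties.
\begin{enumerate}
\item[\rm(a)] $\cN$ is disjoint from $D$, and $C^{-1}R_j\leq|s_j|\leq CR_j$ on $\cN$. For small $\delta$, every $\delta$-separated point close enough to $\Lambda$ lies in $\cN$ and has $t_j\leq C\delta$ for $j<k$.
\item[\rm(b)] On $\cN$,
\begin{equation}\label{eq:polar}
R_1\cdots R_k\,\Omega=\bigwedge_{j=1}^k(dR_j+iR_j\,d\theta_j)\wedge\eta+\Xi .
\end{equation}
Here $\eta$ is pulled back from $V$. In the coframe $dq,\,dp,\,dR_j,\,R_jd\theta_j$ the coefficients of $\Xi$ are smooth functions of $(x,\theta,t)$ up to the boundary $t_j=0$, and they vanish at $t=0$.
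\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $s_j$ to $S_{j-1}$ vanishes simply on $S_j$, and its differential is complex linear. By Taylor's formula,
\begin{equation}\label{eq:taylor}
s_j=c_j\zeta_j+Q_j+\sum_{i<j}(g_{ij}\zeta_i+g'_{ij}\overline\zeta_i).
\end{equation}
Here $c_j$ is a nowhere vanishing function on $S_j$, the $g_{ij},g'_{ij}$ are smooth, and $Q_j$ is a quadratic form in $\zeta_j,\overline\zeta_j$ with smooth coefficients. Since $R_i/R_j=t_i\cdots t_{j-1}$ for $i<j$, the quotient $s_j/\zeta_j$ is a smooth function of $(x,\theta,t)$. At $t=0$ it equals $c_j(x)$. This proves the first half of (a).

For the second half, \eqref{eq:taylor} gives near $\Lambda$
\[
R_j\leq C(|s_j|+R_1+\dots+R_{j-1}),\qquad |s_j|\leq C(R_1+\dots+R_j).
\]
At a $\delta$-separated point the first inequality yields $R_j\leq C|s_j|$ by induction on $j$. The second then yields $|s_j|\leq CR_j+C\delta|s_j|$. So $R_j$ and $|s_j|$ are comparable when $\delta$ is small, and the claim follows.

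The form $s_1\cdots s_k\,\Omega=ds_1\wedge\dots\wedge ds_k\wedge\eta'$ is smooth. Along $S$ the splitting $TX=TS\oplus\bigoplus E_j$ is complex linear, and $ds_j\equiv c_j\,d\zeta_j$ modulo $d\zeta_1,\dots,d\zeta_{j-1}$. Hence along $S$ this form equals $c_1\cdots c_k\,d\zeta_1\wedge\dots\wedge d\zeta_k\wedge\eta$. Multiply it by $\prod R_j/s_j=\prod e^{-i\theta_j}(s_j/\zeta_j)^{-1}$ and use $d\zeta_j=e^{i\theta_j}(dR_j+iR_jd\theta_j)$. This gives (b).
\end{proof}

\subsection{Lagrangian graphs}

Let $P\to\Lambda$ be the flat $T^k$-bundle formed by the unit circles of the $E_j$. It carries the volume form
\[
v=d\theta_1\wedge\dots\wedge d\theta_k\wedge\eta|_\Lambda .
\]
We write $\partial_j=\partial/\partial\theta_j$, and $\nabla$ for the covariant derivative in the horizontal directions. The operator $A$ acts on functions on $P$ through horizontal derivatives. The region $\cN$ is an open subset of $T^*P$, with momenta $p$ and $R_j^2/2$.

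For $\e=(\e_1,\dots,\e_k)\in(0,1]^k$ set
\[
t(\e)=\Big(\frac{\e_1}{\e_2},\dots,\frac{\e_{k-1}}{\e_k},\e_k\Big),\qquad
\kappa(\e)=\max_j t_j(\e),\qquad
\Delta_\e=A-\sum_j\e_j^{-2}\partial_j^2 .
\]
Given $b\in B$ and a function $f$ on $P$, let $\Gamma\colon P\to T^*P$ be the graph of the closed form
\[
a_b+\sum\nolimits_j\tfrac12\e_j^2\,d\theta_j+df .
\]
It is a Lagrangian embedding, given by
\begin{equation}\label{eq:graph}
p=a_b+\nabla f,\qquad R_j=\e_j\sqrt{1+2u_j},\qquad\text{where } u_j=\e_j^{-2}\partial_jf .
\end{equation}
We collect the rescaled derivatives of $f$ into
\[
w_\e(f)=\big(\nabla f,\ \nabla^2f,\ \e_j^{-1}\nabla\partial_jf,\ \e_i^{-1}\e_j^{-1}\partial_i\partial_jf,\ u_j\big).
\]
This is a section of a vector bundle over $P$ which does not depend on $\e$. If $b$, $\kappa(\e)$ and $\sup|w_\e(f)|$ are small, then $\Gamma(P)\subset\cN$.

\begin{lemma}\label{lm:equation}
There is a smooth function $F(b,t,w)$, defined for small $b$, small $t$ with $t_j\geq0$, and small $w$ in this vector bundle, such that
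\[
\im\big(i^{-k}\Gamma^*\Omega\big)=F\big(b,t(\e),w_\e(f)\big)\,v .
\]
The function $F$ is independent of $\e$. Moreover:
\begin{enumerate}
\item[\rm(a)] $F(b,0,0)=0$ for all $b$;
\item[\rm(b)] $\partial_wF(0,0,0)\,w_\e(f)=\Delta_\e f$;
\item[\rm(c)] $\int_PF(b,t(\e),w_\e(f))\,v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use on $P$ the coframe $dq$, $e^j=\e_jd\theta_j$. By \eqref{eq:graph},
\begin{align*}
\Gamma^*(R_jd\theta_j)&=(1+2u_j)^{1/2}\,e^j,\\
\Gamma^*dR_j&=(1+2u_j)^{-1/2}\Big(\e_j^{-1}\nabla\partial_jf+\sum\nolimits_i\e_i^{-1}\e_j^{-1}\partial_i\partial_jf\;e^i\Big).
\end{align*}
The horizontal part of $\Gamma^*dp$ is a smooth function of $b$, $\nabla f$ and $\nabla^2f$, and its $e^j$-component is $\e_j^{-1}\nabla\partial_jf$. Finally, $t_j\circ\Gamma$ is $t_j(\e)$ times a smooth function of the $u_i$. Substitute all this into \eqref{eq:polar} and divide by $R_1\cdots R_k$. The factor $\e_1\cdots\e_k$ cancels against the one in $e^1\wedge\dots\wedge e^k$, and we obtain $F$.

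At $t=0$ the term $\Xi$ drops out, and $i^{-k}\Omega$ is replaced by
\[
\bigwedge\nolimits_j\big(d\theta_j-i\,dR_j/R_j\big)\wedge\eta .
\]
For $w=0$ the pull-back of this form is $d\theta_1\wedge\dots\wedge d\theta_k\wedge\eta|_{\Lambda_b}$, which is real. This is (a). In the linearization at $b=0$, $w=0$, the $j$-th factor contributes $-\e_j^{-2}\partial_j^2f\cdot v$ to the imaginary part. The factor $\eta$ contributes $Af\cdot v$, by \eqref{eq:firstvar}. This is (b).

The form $\Omega$ is closed on $\cN$, and all the graphs $\Gamma$ are homotopic in $\cN$. So $\int_Pi^{-k}\Gamma^*\Omega$ does not depend on $b,\e,f$. Taking $b=0$, $f=0$ and $t(\e)\to0$ shows that it equals $\int_Pv$, which is real. This is (c).
\end{proof}

\section{Holomorphic curves in K3 surfaces}\label{sec:K3}

This section is needed only for smooth divisors in threefolds. Let $S$ be a K3 surface with holomorphic volume form $\eta$ and an arbitrary K\"ahler form $\omega$.

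\begin{proposition}\label{prop:K3}
Suppose that some non-zero class $\gamma_0\in H_2(S;\Z)$ satisfies $\gamma_0\cdot\gamma_0=0$ and $\omega(\gamma_0)=0$. Then $S$ contains a fibred open set whose complement has Hausdorff dimension at most $2$.
\end{proposition}

\subsection{A family of almost complex structures}

Multiply $\eta$ by a constant so that its period on $\gamma_0$ is real, and write $\eta=\alpha+i\beta$. Let $\omega_0$ be the Ricci-flat K\"ahler form cohomologous to $\omega$ \cite{Ya}, and set $\omega_\tau=(1-\tau)\omega_0+\tau\omega$ for $\tau\in[0,1]$. Define $h_\tau>0$ by $(h_\tau\omega_\tau)^2=\alpha^2$.

The forms $h_\tau\omega_\tau,\alpha,\beta$ have equal squares and their mixed products vanish. So at each point they are the three K\"ahler forms of a quaternionic structure. Let $J_\tau$ be the almost complex structure which corresponds to $\alpha$. It is compatible with the symplectic form $\alpha$, and $\beta+ih_\tau\omega_\tau$ has type $(2,0)$ for $J_\tau$. A real $2$-plane is a $J_\tau$-complex line exactly when $\omega_\tau$ and $\beta$ vanish on it. Thus embedded $J_\tau$-holomorphic curves are special Lagrangian submanifolds of $(S,\omega_\tau,\eta)$, and conversely for the phase $0$.

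For $\tau=0$ this is hyperk\"ahler rotation. The surface $(S,J_0)$ is a K3 surface with K\"ahler form $\alpha$. Its N\'eron--Severi lattice consists of the integral classes on which $\omega$ and $\beta$ vanish. This lattice contains $\gamma_0$, so $(S,J_0)$ has an elliptic fibration \cite[Chapters 11 and 17]{Hu}. Let $\gamma$ be the class of a fibre.

We shall use positivity of intersections and the adjunction formula \cite[Appendix E]{MS2}. Since $c_1(S,J_\tau)=0$, the latter says that a simple connected $J_\tau$-holomorphic curve $C$ of genus $g$ has $C\cdot C\geq2g-2$, with equality exactly when $C$ is embedded.

\begin{lemma}\label{lm:classes}
Every simple connected $J_\tau$-holomorphic curve $C$ satisfies $\gamma\cdot C\geq0$. If $\gamma\cdot C=0$ and $C$ has positive genus, then $C$ is an embedded torus whose class is a positive multiple of $\gamma$.
\end{lemma}

\begin{proof}
The class of $C$ lies in the N\'eron--Severi lattice of $(S,J_0)$, has square at least $-2$, and has positive $\alpha$-area. By Riemann--Roch it is effective on $(S,J_0)$, so $\gamma\cdot C\geq0$. In the second case $C\cdot C\geq0$ and $\gamma\cdot C=0$. By the Hodge index theorem $[C]$ is a multiple of $\gamma$, which is positive by the area. Hence $C\cdot C=0$, and adjunction finishes the proof.
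\end{proof}

\subsection{Spheres}

Let $\Sigma_\tau$ be the union of the images of all non-constant $J_\tau$-holomorphic spheres of $\alpha$-area at most $\alpha(\gamma)$.

\begin{lemma}\label{lm:spheres}
The set $\Sigma_\tau$ is compact and has Hausdorff dimension at most $2$. In particular $S\setminus\Sigma_\tau$ is open, dense and connected.
\end{lemma}

\begin{proof}
Compactness follows from Gromov's theorem \cite{Gr}. We drop the index $\tau$. Let $u\colon(S^2,\mathbf j)\to(S,J)$ be non-constant and holomorphic, and let $\xi$ lie in the kernel of the linearized Cauchy--Riemann operator $D_u$. We claim that $\xi$ is tangent to $u$ wherever $du\neq0$.

The forms $\omega$ and $\beta$ vanish on complex lines. So for any map $u'$, the pull-backs $u'^*\omega$ and $u'^*\beta$ are pointwise bilinear in $du'$ and $\overline\partial_Ju'$. Their first variations at $u$ in the direction $\xi$ therefore vanish. By Cartan's formula the $1$-forms
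\[
\varphi=\omega(\xi,du\,\cdot\,),\qquad\psi=\beta(\xi,du\,\cdot\,)
\]
are closed. Since $\beta+ih\omega$ has type $(2,0)$, we have $\psi=(h\circ u)\,\varphi\circ\mathbf j$. Write $\varphi=dg$. Then $d\big((h\circ u)\,dg\circ\mathbf j\big)=0$. Multiplying by $g$ and integrating gives $\varphi=0$. The image of $du$ is Lagrangian for $\omega$, so it contains $\xi$. This proves the claim.

Let $\cM_d$ be the space of non-constant holomorphic spheres $u$ with $\dim\ker D_u=d$. Given $u_0\in\cM_d$, choose a finite-dimensional complement $E$ to the image of $D_{u_0}$, consisting of smooth sections, and extend it to nearby maps by parallel transport. The maps $u$ near $u_0$ with $\overline\partial_Ju\in E$ form a smooth $d$-dimensional manifold $\mathcal K$, which contains all nearby holomorphic spheres. At $u\in\mathcal K\cap\cM_d$ we have $T_u\mathcal K\supset\ker D_u$, and the two spaces are equal by dimension. By the claim and by continuity, the smooth evaluation map $\mathcal K\times S^2\to S$ has rank at most $2$ on $(\mathcal K\cap\cM_d)\times S^2$.

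The image of the set where a smooth map has rank at most $2$ has Hausdorff dimension at most $2$ \cite[Theorem 3.4.3]{Fe}. Countably many such $\mathcal K$ cover all the $\cM_d$, which gives the bound. Finally, a closed set of Hausdorff dimension at most $2$ is nowhere dense in a connected $4$-manifold and does not separate it.
\end{proof}

\subsection{Tori}

By a \emph{$\tau$-torus} we mean an embedded $J_\tau$-holomorphic torus in a class $\lambda\gamma$ with $0<\lambda\leq1$. Let $\mathcal R_\tau$ be the union of all $\tau$-tori. Distinct $\tau$-tori have intersection number zero and so are disjoint. Each is regular by Example \ref{ex:regular}(2). Hence $\mathcal R_\tau$ is a fibred open set.

\begin{lemma}\label{lm:limit}
If $\tau_i\to\tau$, $x_i\in\mathcal R_{\tau_i}$ and $x_i\to x\notin\Sigma_\tau$, then $x\in\mathcal R_\tau$.
\end{lemma}

\begin{proof}
The $\tau_i$-tori through $x_i$ have area at most $\alpha(\gamma)$. By Gromov compactness, with varying domains and almost complex structures \cite{Gr,IS}, a subsequence converges to a connected nodal $J_\tau$-holomorphic curve through $x$. Its class is a positive multiple of $\gamma$, and its non-constant components cover simple curves $C_l$. A positive combination of the numbers $\gamma\cdot C_l$ equals zero. By Lemma \ref{lm:classes} they all vanish. One of the $C_l$ contains $x$. Its area is at most $\alpha(\gamma)$, and it is not a sphere because $x\notin\Sigma_\tau$. By Lemma \ref{lm:classes} it is a $\tau$-torus.
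\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K3}]
Let $I=\{\tau:\mathcal R_\tau\neq\emptyset\}$. Then $0\in I$, and $I$ is open by Theorem \ref{thm:McLean}(b). Let $\tau\in I$. The set $\mathcal R_\tau\setminus\Sigma_\tau$ is non-empty and open, and by Lemma \ref{lm:limit} it is closed in the connected set $S\setminus\Sigma_\tau$. Hence
\[
\mathcal R_\tau\supset S\setminus\Sigma_\tau\qquad\text{for }\tau\in I .
\]
In particular $\mathcal R_\tau$ is dense. If $\tau_i\in I$ and $\tau_i\to\tau$, then any $x\notin\Sigma_\tau$ is a limit of points $x_i\in\mathcal R_{\tau_i}$, and so $\tau\in I$ by Lemma \ref{lm:limit}. Thus $I=[0,1]$, and $\mathcal R_1$ is the required set.
\end{proof}

\section{Existence theorems}\label{sec:main}

\subsection{Statement of the main theorems}

Recall that $\omega$ is an arbitrary K\"ahler form on $X$.

\begin{theorem}\label{thm:lift}
Let $S$ be an ordered stratum of codimension $k$, and let $\Lambda\subset S^\circ$ be a special Lagrangian submanifold satisfying \eqref{eq:chern}. Then there are a ball $B\subset H^1(\Lambda;\R)$ about $0$, constants $\delta,C>0$, and a smooth family of special Lagrangian submanifolds
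\[
L_{b,\e}\subset X\setminus D,\qquad b\in B,\quad\kappa(\e)<\delta,
\]
with the following properties.
\begin{enumerate}
\item[\rm(i)] $L_{b,\e}$ is diffeomorphic to the $T^k$-bundle $P\to\Lambda$. It lies within distance $C\kappa(\e)$ of $\Lambda_b$, and $C^{-1}\e_j\leq|s_j|\leq C\e_j$ on it.
\item[\rm(ii)] If $\Lambda$ is regular, then the $L_{b,\e}$ are disjoint tori, and they are the fibres of a fibred open set. For some $\delta'>0$, this set contains all $\delta'$-separated points in a neighbourhood $U$ of $\Lambda$.
\end{enumerate}
\end{theorem}

For $k=1$ the $L_{b,\e}$ are circle bundles which collapse onto $\Lambda_b$ as $\e\to0$, and in case (ii) they cover the whole punctured neighbourhood $U\setminus D$.

\begin{theorem}\label{thm:corner}
Suppose that $D$ has a zero-dimensional stratum. Then there is an open set $W\subset X\setminus D$, fibred by special Lagrangian $n$-tori, such that
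\[
\frac{\mu(X_T\setminus W)}{\mu(X_T)}=O(1/T)\qquad\text{as } T\to\infty .
\]
\end{theorem}

\begin{theorem}\label{thm:fano}
Suppose that one of the following holds.
\begin{enumerate}
\item[\rm(a)] The smallest strata of $D$ are curves.
\item[\rm(b)] $X$ is a Fano threefold, $D$ is smooth, and $c_1(X)$ lies in every rational subspace of $H^2(X;\R)$ which contains $[\omega]$.
\end{enumerate}
Then for every $\varrho>0$ there is an open set $W\subset X\setminus D$, fibred by special Lagrangian $n$-tori, such that
\[
\limsup_{T\to\infty}\frac{\mu(X_T\setminus W)}{\mu(X_T)}\leq\varrho .
\]
\end{theorem}

The condition on $[\omega]$ in (b) holds when $[\omega]$ is proportional to $c_1(X)$, and hence always when $b_2(X)=1$. It also holds for all classes outside a countable union of hyperplanes. A singular simple normal crossing divisor in a threefold has a stratum of dimension at most one. So for such K\"ahler classes Theorems \ref{thm:corner} and \ref{thm:fano} together cover every simple normal crossing anticanonical divisor in every Fano threefold.

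\subsection{Proof of Theorem \ref{thm:lift}}

We use the notation of Section \ref{sec:model} and abbreviate $\kappa=\kappa(\e)$. Constants $C$ are independent of $b$ and $\e$.

\subsubsection*{Step 1: Solving the equation}

Fix an integer $N>n/2+1$. We use the Sobolev spaces of $P$ for one fixed metric, independent of $\e$. Write $\|\cdot\|$ for the $H^N$-norm, and let a subscript $0$ indicate mean zero with respect to $v$. On $H_0^{N+2}$ we use the norm $\|f\|_\e=\|\Delta_\e f\|$. By Lemma \ref{lm:elliptic}, the map $\Delta_\e\colon H^{N+2}_0\to H^N_0$ is bijective and
\begin{equation}\label{eq:uniform}
\|w_\e(f)\|\leq C\|f\|_\e .
\end{equation}

Since $N>n/2$, composition with $F$ is a smooth map on a small ball of $H^N$. Its derivatives of order at most two in $(b,t,w)$ are bounded there. Put
\[
\cF(f)=F\big(b,t(\e),w_\e(f)\big).
\]
By Lemma \ref{lm:equation}(c), $\cF$ takes values in $H_0^N$. Parts (a) and (b) of that lemma, together with \eqref{eq:uniform}, give
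\begin{equation}\label{eq:contraction}
\|\cF(0)\|\leq C\kappa,\qquad
\|D\cF(f)g-\Delta_\e g\|\leq C\big(|b|+\kappa+\|f\|_\e\big)\|g\|_\e .
\end{equation}

Choose $r>0$, and then $B$ and $\delta$, so small that the last coefficient is at most $\frac12$ for $\|f\|_\e\leq r$, and so that $\|\cF(0)\|\leq r/2$. Then $f\mapsto f-\Delta_\e^{-1}\cF(f)$ is a contraction of the ball $\{\|f\|_\e\leq r\}$. Its fixed point $f=f_{b,\e}$ satisfies
\begin{equation}\label{eq:size}
\cF(f)=0,\qquad\|w_\e(f)\|\leq C\|f\|_\e\leq C\kappa .
\end{equation}

For small $r$ the equation $\cF(f)=0$ is elliptic at $f$, since in the coframe $dq,e^j$ its symbol is close to that of $\Delta_\e$. As $f$ is of class $C^3$, it is smooth. By \eqref{eq:contraction} the linearization is invertible, with $\|g\|_\e\leq2\|D\cF(f)g\|$. The implicit function theorem and elliptic regularity show that $f_{b,\e}$ depends smoothly on $(b,\e)$.

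Let $L_{b,\e}=\Gamma(P)$. It is an embedded Lagrangian submanifold of $\cN$ on which $\im(i^{-k}\Omega)$ vanishes. Statement (i) follows from \eqref{eq:graph}, \eqref{eq:size} and Lemma \ref{lm:polar}(a).

\subsubsection*{Step 2: Dependence on the parameters}

Put $\ell_j=\log\e_j$. Let a dot denote the derivative with respect to one of the $\ell_j$ or one of the linear coordinates of $b$. We claim that
\begin{equation}\label{eq:derivative}
\big\|\big(w_\e(f_{b,\e})\big)^{\textstyle\cdot}\,\big\|\leq C\kappa .
\end{equation}
Differentiating \eqref{eq:size} gives
\[
D\cF(f)\dot f=-\,\partial_bF\cdot\dot b-\partial_tF\cdot\dot t-\partial_wF\cdot\dot w_\e(f),
\]
where $\dot w_\e(f)$ is the derivative of $w_\e$ with $f$ held fixed. Each term on the right has norm $O(\kappa)$:
\begin{itemize}
\item $\partial_bF(b,0,0)=0$ by Lemma \ref{lm:equation}(a), while $t(\e)$ and $w_\e(f)$ are $O(\kappa)$;
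\item each component of $\dot t$ is $0$ or $\pm t_j(\e)$;
\item each component of $\dot w_\e(f)$ is $0$, $-1$ or $-2$ times the same component of $w_\e(f)$.
\end{itemize}
Hence $\|\dot f\|_\e\leq C\kappa$. The derivative in \eqref{eq:derivative} equals $\dot w_\e(f)+w_\e(\dot f)$, so the claim follows from \eqref{eq:uniform}.

\subsubsection*{Step 3: The fibration}

Assume that $\Lambda$ is regular. In the variables $(b,\ell)$ the parameter domain
\[
\mathcal D=B\times\{\ell_j-\ell_{j+1}<\log\delta\ \ (j<k),\ \ \ell_k<\log\delta\}
\]
is convex. Fix a point $y\in P$ over $q\in\Lambda$. Let $\phi_y(b,\ell)\in T_q^*\Lambda\times\R^k$ be the value of $(p,\log R_1,\dots,\log R_k)$ at the point of $L_{b,\e}$ over $y$. Let $\mathrm{ev}_q\colon H^1(\Lambda;\R)\cong\cH(\Lambda)\to T_q^*\Lambda$ be the evaluation. It is an isomorphism, and its inverse is bounded uniformly in $q$.

By \eqref{eq:graph}, \eqref{eq:size}, \eqref{eq:derivative} and Theorem \ref{thm:McLean}(a),
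\[
\phi_y(b,\ell)=(\mathrm{ev}_q\,b,\ \ell)+\psi_y(b,\ell),\qquad
|\psi_y|\leq C(|b|^2+\kappa),\quad|D\psi_y|\leq C(|b|+\kappa).
\]
Shrink $B$ and $\delta$ so that $D\psi_y$ has less than half the smallest singular value of the linear part. Since $\mathcal D$ is convex, $\phi_y$ is then an open embedding. The map $\mathcal D\times P\to\cN$ given by the family commutes with the projections to $P$, so it too is an open embedding. Thus the $L_{b,\e}$ are the fibres of a proper submersion. Compact connected fibres of a Lagrangian fibration are tori.

It remains to find the image. Let $r_1\leq1$ be at most half the radius of $B$. Consider a point of $\cN$ over $y$ with $|p|\leq\delta''$ and all $t_j\leq\delta''$, and put $z_0=(\mathrm{ev}_q^{-1}p,\log R)$. If $\delta''$ is small, the ball of radius $r_1$ about $z_0$ lies in $\mathcal D$. By the inverse function theorem, its image contains the ball of radius $cr_1$ about $\phi_y(z_0)$, with $c>0$ uniform. But $|\phi_y(z_0)-(p,\log R)|\leq C\delta''$. So for small $\delta''$ the point lies on one of the tori. By Lemma \ref{lm:polar}(a) this includes all $\delta'$-separated points near $\Lambda$ when $\delta'$ is small. \qed

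\subsection{Proof of Theorems \ref{thm:corner} and \ref{thm:fano}}

Let $Z$ be the union of the strata of largest codimension $k$. These strata are compact and pairwise disjoint, and each satisfies $S=S^\circ$.

\subsubsection*{Step 1: Tori in the smallest strata}

We claim that $Z$ contains a fibred open set $Z'$ of full measure whose fibres are regular and satisfy \eqref{eq:chern}.

If $Z$ is finite we take $Z'=Z$. If $S\subset Z$ is a curve, then it has a nowhere vanishing holomorphic $1$-form, so it is an elliptic curve. It is fibred by parallel closed straight lines. These are special Lagrangian, and \eqref{eq:chern} is empty for circles.

In case (b) of Theorem \ref{thm:fano}, $Z=D$ is a K3 surface. The group $H^2(X;\Z)$ has rank $b_2\leq10$ \cite{MM}. It embeds in the N\'eron--Severi lattice of $D$, with signature $(1,b_2-1)$. Its orthogonal complement in $H^2(D;\Z)$ has signature $(2,20-b_2)$. By Meyer's theorem \cite[Chapter IV]{Se}, the complement contains a non-zero vector of square zero. So Proposition \ref{prop:K3} applies and gives $Z'$, with regular fibres by Example \ref{ex:regular}(2).

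For a fibre $\Lambda$, the classes in $H^2(X;\R)$ which vanish on $\Lambda$ form a rational subspace containing $[\omega]$. By hypothesis this subspace contains $c_1(X)=c_1(\cO(D))$. This is \eqref{eq:chern}.

\subsubsection*{Step 2: Assembling the fibred set}

Each fibre $\Lambda$ of $Z'$ has a neighbourhood $U$ for which Theorem \ref{thm:lift}(ii) holds for all $k!$ orderings. We may assume that the $\Lambda_b$, $b\in\overline B$, are fibres of $Z'$. Choose finitely many pairwise disjoint compact sets $K_i\subset Z'$, each a union of fibres and each contained in one of these neighbourhoods. By inner regularity of the measure we can make $\vol(Z\setminus K)$ as small as we like, where $K=\bigcup K_i$. If $Z$ is finite we take $K=Z$.

Choose pairwise disjoint open sets $O_i\supset K_i$ in $X$. For each $i$ and each ordering, keep those tori of the corresponding family which are contained in
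\[
O_i\cap\{|s_1|<\dots<|s_k|\}.
\]
This is an open condition on $(b,\e)$, and the displayed sets are pairwise disjoint. So the union $W$ of the tori we keep is a fibred open set.

Let $\delta_1$ be small, and consider a $\delta_1$-separated point very close to $K_i$. By Theorem \ref{thm:lift}(ii) it lies on some $L_{b,\e}$. By part (i), $\kappa(\e)$ is as small as we please. Therefore $|s_1|<\dots<|s_k|$ on $L_{b,\e}$, and $L_{b,\e}$ is close to $\Lambda_b$. The fibre $\Lambda_b$ passes close to $K_i$, so it is close to a fibre contained in $K_i$. Hence $L_{b,\e}\subset O_i$, and the point belongs to $W$.

Thus $W$ satisfies the hypothesis of Lemma \ref{lm:measure}, and
\[
\frac{\mu(X_T\setminus W)}{\mu(X_T)}\leq\frac Cc\,\vol(Z\setminus K)+O(1/T).
\]
This proves both theorems. \qed

\section{Other results}\label{sec:other}

\subsection{Divisors with worse singularities}

The proof of Theorem \ref{thm:lift} uses only a neighbourhood of $\Lambda$. So let $D$ be any anticanonical divisor, and suppose that at one point it consists of $n$ smooth reduced branches crossing transversally. Then for every K\"ahler form, $X\setminus D$ contains a non-empty open set fibred by special Lagrangian tori.

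\subsection{Real hypersurfaces}

Let $D\subset\C P^n$ be a smooth hypersurface of degree $n+1$ defined over $\R$, and let $\omega$ be the Fubini--Study form. Every component $\Lambda$ of the real locus of $D$ is special Lagrangian in $D$; this source of examples was used by Bryant \cite{Br}. The bundle $\cO(D)|_\Lambda$ is the complexification of a real line bundle, so its Chern class is $2$-torsion and \eqref{eq:chern} holds. By Theorem \ref{thm:lift}, $\C P^n\setminus D$ contains a family of special Lagrangian circle bundles over $\Lambda$, of dimension $b_1(\Lambda)+1$.

\subsection{The condition on the Chern class}

For $k=1$, condition \eqref{eq:chern} cannot be dropped. Let $U$ be a tubular neighbourhood of $\Lambda$ in $X$. Suppose that $L\subset U\setminus D$ is a Lagrangian copy of the normal circle bundle over $\Lambda$, whose fibre bounds a disc of non-zero area in $U$. On $U$ we have $\omega=d\lambda$. Then $\lambda|_L$ is a closed form with non-zero integral over the fibre. By the Gysin sequence, the real Euler class of the circle bundle vanishes, and this is \eqref{eq:chern}. For the submanifolds $L_{b,\e}$ the area in question is $\pi\e_1^2$.

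\appendix
\section{Appendix: The uniform elliptic estimate}\label{app}

\begin{lemma}\label{lm:elliptic}
For every $\e\in(0,1]^k$ the operator $\Delta_\e\colon H_0^{N+2}(P)\to H_0^N(P)$ is bijective, and
\[
\|w_\e(f)\|_{H^N}\leq C\,\|\Delta_\e f\|_{H^N},
\]
with $C$ independent of $\e$.
\end{lemma}

\begin{proof}
The operators $A$ and $-i\partial_1,\dots,-i\partial_k$ are symmetric on $L^2(P,v)$. They commute, because the connection is flat and the coefficients of $A$ come from $\Lambda$. The operator $A-\sum\partial_j^2$ is elliptic on the closed connected manifold $P$. So there is an orthonormal basis of joint eigenfunctions, with eigenvalues $\lambda\geq0$ and $\nu_1,\dots,\nu_k\in\Z$.

Put $M=1+\lambda+\sum\nu_j^2$. The $H^r$-norm of a function is equivalent to the $\ell^2$-norm of its coefficients weighted by $M^{r/2}$, with constants that do not involve $\e$. On the non-constant eigenfunctions, $\lambda+\sum\nu_j^2$ is bounded below by a positive constant.

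The eigenvalue of $\Delta_\e$ is $Q=\lambda+\sum\nu_j^2/\e_j^2$. Since $\e_j\leq1$ and the $\nu_j$ are integers, on non-constant eigenfunctions we have
\[
M\leq CQ,\qquad\frac{|\nu_j|}{\e_j}\leq Q^{1/2},\qquad\frac{|\nu_j|}{\e_j^2}\leq Q .
\]
Also $Q\leq M\max_j\e_j^{-2}$, so $\Delta_\e$ is bijective. The three inequalities show that $C\|\Delta_\e f\|_{H^N}$ bounds each of
\[
\|f\|_{H^{N+2}},\qquad\|\e_j^{-1}\partial_jf\|_{H^{N+1}},\qquad
\|\e_i^{-1}\e_j^{-1}\partial_i\partial_jf\|_{H^N},\qquad\|\e_j^{-2}\partial_jf\|_{H^N}.
\]
These four norms control all components of $w_\e(f)$ in $H^N$.
\end{proof}

\end{document}
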